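\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{fullpage,amsmath,amssymb,amsthm,mdframed,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\SSS}{\mathcal{S}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\R}{\mathrm{R}}
\newcommand{\AC}{\mathrm{AC}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\dens}{\mathrm{dens}}

\begin{document}
\title{The direct sum property fails in the multi-party setting}
\author{Claude}
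\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For two parties, information complexity and message compression show that solving $n$ instances of a communication problem costs at least about $\sqrt n$ times as much as solving one. We prove that no such theorem holds in the multi-party setting.

Our main result is a total Boolean function for four parties whose worst-case randomized communication complexity is $k\pm O(\log k)$, while $n$ instances can be solved with $k+O(n\log(kn))$ bits. Thus $o(k/\log k)$ instances cost only $1+o(1)$ times as much as one, and the amortized complexity is exponentially smaller than the one-shot complexity. For search problems, three parties suffice. With two senders and one receiver, one instance can need $k-O(\log k)$ bits while $n$ instances need at most $k+3n$. If the senders produce the outputs, exponentially many instances can cost only a constant times as much as one. Consequently, no notion of multi-party information cost has both of the properties on which two-party direct sum theorems rest.
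\end{abstract}

\section{Introduction}

The \emph{direct sum} question asks whether $n$ instances of a problem need about $n$ times the resources of one instance~\cite{FKNN}. For randomized communication, the principal approach is \emph{information complexity}~\cite{CSWY,BBCR}, and it has two steps. A protocol for $n$ instances with $C$ bits of communication is first turned into a protocol for one instance that reveals $O(C/n)$ bits of information. The latter is then compressed. In this way Barak, Braverman, Chen and Rao~\cite{BBCR} proved that every two-party Boolean function satisfies
\begin{equation}\label{eq:bbcr}
\R(f^n)=\tilde\Omega\big(\sqrt n\cdot\R(f)\big),
\end{equation}
where $\R$ is the randomized communication complexity and $\tilde\Omega$ hides logarithmic factors. Braverman and Rao~\cite{BR} showed that information complexity equals amortized communication, and Braverman~\cite{Bra} showed that a protocol revealing $I$ bits can be simulated with $2^{O(I+1)}$ bits.

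There has been a sustained effort to carry this theory to more parties. Information measures have been proposed for the coordinator model~\cite{BEOPV}, the blackboard model~\cite{BO,KOS} and peer-to-peer networks~\cite{KRU}. Direct sum theorems are known for some simultaneous message models~\cite{CSWY,JK}. Anshu and Yao~\cite{AY}, motivated by the direct sum question, gave one-shot compression schemes for two senders and a receiver whose inputs are arbitrarily correlated. They asked for a proper notion of information complexity for interactive multi-party communication.

We show that for correlated inputs the direct sum theorem that such a notion should deliver is false. Our examples share one ingredient. Let $\Sigma=\{0,1\}^{2k}$, and let $h:\Sigma^N\times\Sigma^N\to\{0,1\}^k$ be a function known to everyone. It defines a bipartite graph. On each side, the vertices are the triples $(i,U,\sigma)\in[N]\times\Sigma^N\times\{0,1\}^k$. The left vertex $(i,U,\sigma)$ is adjacent to the right vertex $(i,V,\sigma)$ when $\sigma=h(U,V)$, and there are no other edges. We say that $(i,U,\sigma)$ lies \emph{over} $u\in\Sigma$ if $U_i=u$. An edge lies over $(u,v)$ if its left end lies over $u$ and its right end over $v$.

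\vspace{0.1in}
\noindent{\bf Task 1:} Alice holds $u\in\Sigma$, Bob holds $v\in\Sigma$, and Charlie holds both. Alice must output a left vertex over $u$ and Bob a right vertex over $v$, and the two must be adjacent.
\vspace{0.1in}

In Task 1 the outputs are distributed. In the next task, as in~\cite{AY}, they are produced by a receiver with side information.

\vspace{0.1in}
\noindent{\bf Task 2:} Alice holds $u$ and one bit for each left vertex. Bob holds $v$ and one bit for each right vertex. Charlie holds $(u,v)$. He must output an edge over $(u,v)$ together with the bits at its two ends.
\vspace{0.1in}

The standard form of the direct sum question concerns functions. To reach it we add one party. The precise definition is in Section~\ref{sec:main}.

\vspace{0.1in}
\noindent{\bf Task 3:} Alice and Bob hold short labels for the vertices. Charlie and Dave both hold $(u,v)$, and they hold additive shares of a table for each edge. The labels at the ends of an edge select one entry of its table. The parties must decide whether all selected entries over $(u,v)$ are equal and point to a certificate of this fact.

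\subsection*{Our results}

For suitable $N$ and $h$ we prove the following. The lower bounds hold on a blackboard, with public coins and any number of rounds.
\begin{itemize}
\item Task 3 defines a total Boolean function $f$ with
\[
\R(f)=k\pm O(\log k),\qquad \R(f^n)\le k+O(n\log(kn))
\]
(Theorem~\ref{thm:main}). So $\R(f^n)\le(1+o(1))\R(f)$ for $n=o(k/\log k)$. This range is optimal up to the logarithm, since $n$ answers need $n-O(1)$ bits. The amortized complexity of $f$ is $O(\log k)$.
\item One instance of Task 2 needs $k-O(\log k)$ bits, whereas $n$ instances can be solved deterministically with $k+3n$ bits (Theorem~\ref{thm:task2}). One instance of Task 1 needs $k/2-4$ bits, whereas $2^{\lfloor k/2\rfloor}$ instances can be solved with $k$ bits in total (Theorem~\ref{thm:task1}). Task 1 is also a three-party number-on-the-forehead problem.
\item Consider any cost measure that supports the first step of the two-party argument. There are three-party protocols with $C$ bits of communication and cost $2^{-\Omega(C)}$ that cannot be simulated with $o(C)$ bits (Corollary~\ref{cor:noIC}). In this sense the question of~\cite{AY} has a negative answer.
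\end{itemize}

\subsection*{Our techniques}

Given $N$ instances, Alice knows the tuple $U$ of all her strings and Bob knows the tuple $V$. One announcement of $h(U,V)$ then identifies an edge for every instance. For a single instance and a random $h$, agreeing on an edge takes about $k$ bits. The idea of an answer that describes a whole tuple of questions is due to Feige and Verbitsky~\cite{FV}, who used it to limit parallel repetition; see also~\cite{HHR}. Task 1 is a game of their kind, played with an informed helper.

The main difficulty is to obtain a function, whose value cannot depend on the edge that was found. Every edge must then yield the same answer. A party who held the data of all edges could exploit this redundancy and dispense with finding an edge. We prevent this by splitting the data between two parties and hiding the useful entry of each edge among many others. A short protocol reveals the labels of few vertices, and no two of these are adjacent. Hence every table entry remains unlikely to be a selected one, and Shearer's inequality shows that the selected entries go unnoticed. This last step is a corruption bound~\cite{Raz}, with Shearer's inequality used as by Rao and Sinha~\cite{RS}. The function is made total by a cheat sheet~\cite{ABK,ABB}, verified with the tensor test of~\cite{ALMSS}.

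\subsection*{Organisation}

Section~\ref{sec:prelim} fixes the model and collects standard facts. Section~\ref{sec:three} constructs the graph and treats three parties. Section~\ref{sec:main} proves the main theorem and compares it with earlier separations. Section~\ref{sec:cons} draws the consequence for information complexity.

\section{Preliminaries}\label{sec:prelim}

Logarithms are to base $2$, and $k$ is always sufficiently large. The \emph{density} $\dens(\A)$ of a subset $\A$ of a finite set is the fraction of that set which it occupies. For a random variable $X$ with values in $\mathcal X$, the \emph{deficiency} is
\[
\Delta(X)=\log|\mathcal X|-\mathrm H(X),\qquad \Delta(X\mid Y)=\log|\mathcal X|-\mathrm H(X\mid Y).
\]
It is non-negative, does not decrease under conditioning, and obeys the chain rule. If $X$ is uniform on $\A$, then $\Delta(X)=\log(1/\dens(\A))$.

\begin{definition}
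In a \emph{protocol}, the parties have public coins and write bits on a blackboard. The cost is the worst-case number of bits written. For a function, the output is determined by the transcript and the coins. For a search problem, a party's output may also depend on its own input. For a problem $F$ we use the following notation.
\begin{itemize}
\item $\R(F)$ is the least cost of a protocol that errs with probability at most $1/3$ on every input.
\item $F^n$ is the problem of solving $n$ instances of $F$, all correctly.
\item $\AC(F)=\limsup_n C_n/n$, where $C_n$ is the least cost for $n$ instances when each instance separately is allowed error $1/3$. This is the \emph{amortized complexity}.
\end{itemize}
\end{definition}

A blackboard protocol can be run over private links to Charlie, who relays every bit. For three or four parties this changes the cost by a constant factor. To bound $\R(F)$ from below, it suffices to bound the error of deterministic protocols under one input distribution. When several parties hold the same string, we regard them as holding separate inputs that happen to be equal.

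\begin{fact}\label{fact:box}
A deterministic protocol of cost $q$ has at most $2^q$ transcripts. The inputs leading to a given transcript form a product set, with one \emph{side} for each party.
\end{fact}

\begin{fact}[Pinsker's inequality]\label{fact:pinsker}
The total variation distance between $X$ and the uniform distribution is at most $\sqrt{\Delta(X)}$.
\end{fact}

\begin{fact}[Shearer's inequality]\label{fact:shearer}
Let $X=(X_j)_{j\in J}$ take values in a product set. Then $\sum_j\Delta(X_j)\le\Delta(X)$. If $P$ is a random subset of $J$ that contains each $j$ with probability at most $p$, then $\Ex_P\,\Delta(X_P)\le p\,\Delta(X)$. Both statements also hold conditioned on a further random variable.
\end{fact}
\begin{proof}
Order $J$. For every fixed $P$, the chain rule gives $\Delta(X_P)\le\sum_{j\in P}\Delta(X_j\mid X_{<j})$. These terms are non-negative, and their sum over all of $J$ is $\Delta(X)$.
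\end{proof}

\begin{fact}[Chernoff bound, {\cite[Theorem 4.4]{MU}}]\label{fact:chernoff}
A sum of independent indicators with mean at most $\lambda$ is at least $6\lambda$ with probability at most $2^{-6\lambda}$.
\end{fact}

\begin{fact}\label{fact:tests}
Let $r,r_0,r_1,r_2$ be independent uniform vectors over $\FF_2$. A non-zero vector $x$ has $\langle r,x\rangle=1$ with probability $1/2$. A non-zero tensor $x$ of order three has $\langle r_0\otimes r_1\otimes r_2,x\rangle=1$ with probability at least $1/8$.
\end{fact}The second statement follows by applying the first one to each factor in turn.

\section{Failure of direct sum for three parties}\label{sec:three}

\subsection{Revisiting the two-party argument}

This subsection is only motivation. In~\cite{BBCR}, the real input is placed in a random coordinate $i$ of a protocol for $n$ instances. The remaining coordinates are filled with dummy inputs. Alice's dummy inputs before $i$ and Bob's after $i$ are drawn from the public coins, and the missing halves are drawn privately. The result is an ordinary protocol for one instance, in which enough stays hidden for the chain rule to divide the information by $n$.

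Now let three parties hold $u$, $v$ and $(u,v)$. If these three inputs are independent given some public variable, then that variable determines both $u$ and $v$. So a dummy coordinate cannot be kept partly hidden using private coins. This matters for a message such as $h(U,V)$. It says almost nothing about any one coordinate while the others are hidden, yet it says a great deal once they are public. We show that this obstacle cannot be avoided by a better embedding.

\subsection{A graph in which edges are hard to agree on}

Write $\LL$, $\RR$ and $\E$ for the left vertices, right vertices and edges of the graph of $h$. Write $\E(u,v)$ for the set of edges over $(u,v)$; it is never empty. A \emph{selection} is a map that assigns to each element of $\Sigma$ a vertex over it, on a fixed side of the graph.

\begin{lemma}\label{lem:hash}
For every $N\le2^{k/2}$ there is a function $h$ such that all selections $a:\Sigma\to\LL$ and $b:\Sigma\to\RR$ satisfy
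\[
\Pr_{u,v}\big[a(u)\text{ is adjacent to }b(v)\big]\le 6N2^{-k},
\]
where $u,v$ are independent and uniform.
\end{lemma}
\begin{proof}
Choose $h$ uniformly at random and put $K=|\Sigma|=2^{2k}$. Fix $a$, $b$ and $i\in[N]$. Consider the pairs $(u,v)$ for which both vertices have first component $i$, say $a(u)=(i,U,\sigma)$ and $b(v)=(i,V,\sigma')$. Since $U_i=u$ and $V_i=v$, different pairs give different arguments $(U,V)$ of $h$. The events that these pairs are adjacent are therefore independent, and each has probability at most $2^{-k}$. By Fact~\ref{fact:chernoff} with $\lambda=K^22^{-k}=K2^k$, the number of adjacent pairs reaches $6K^22^{-k}$ with probability at most $2^{-6K2^k}$.

Each side has $NK^N2^k\le2^{4kN}$ vertices, so there are at most $N2^{8kNK}$ choices of $(a,b,i)$. As $N\le 2^{k/2}$, we have $N2^{8kNK}2^{-6K2^k}<1$. Thus some $h$ works for all choices. Summing over $i$ gives the lemma.
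\end{proof}

From now on $h$ is as in Lemma~\ref{lem:hash}.

\subsection{Bounds for Tasks 1 and 2}

\begin{theorem}\label{thm:task1}
Let $F_1$ be Task 1 with $N=2^{\lfloor k/2\rfloor}$. Then $F_1^N$ has a deterministic protocol of cost $k$. On uniform $(u,v)$, every protocol that solves $F_1$ with probability at least $2/3$ has cost at least $k/2-4$.
\end{theorem}
\begin{proof}
Let $U$ and $V$ be the tuples of the $N$ inputs of Alice and Bob. Charlie announces $\sigma=h(U,V)$. For instance $i$, Alice outputs $(i,U,\sigma)$ and Bob outputs $(i,V,\sigma)$.

For the lower bound, take a deterministic protocol of cost $q$. We may assume that the outputs always lie over $u$ and $v$. For each transcript, the output rules of Alice and Bob are then selections. By Lemma~\ref{lem:hash} and a union bound over transcripts, the success probability is at most $2^q\cdot6N2^{-k}$. Hence $q\ge k-\log N-\log9$.
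\end{proof}

Task 1 is a number-on-the-forehead problem: put $v$ on Alice's forehead, $u$ on Bob's, and nothing on Charlie's.

The remaining lower bounds share one lemma. Let $\Gamma$ be a set of $M$ labels. Suppose that Alice holds $(u,\alpha)$ with $\alpha\in\Gamma^{\LL}$, that Bob holds $(v,\beta)$ with $\beta\in\Gamma^{\RR}$, and that the other parties hold arbitrary inputs. Fix a deterministic protocol and a number $\gamma\in(0,1)$.

For a transcript $\tau$, let $\A_{\tau,u}$ be the set of $\alpha$ such that $(u,\alpha)$ is in Alice's side of $\tau$. Call this set \emph{large} if its density is at least $2^{-2k}$. In that case, call a left vertex $a$ \emph{exposed} by $(\tau,u)$ if, for $\alpha$ uniform on $\A_{\tau,u}$, some value of $\alpha(a)$ has probability greater than $1/M+\gamma$. Define $\B_{\tau,v}$ and exposed right vertices in the same way. The triple $(\tau,u,v)$ is \emph{safe} if both sets are large and no edge of $\E(u,v)$ has both ends exposed.

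\begin{lemma}\label{lem:safe}
Let $u,v,\alpha,\beta$ be independent and uniform, and let the protocol have cost $q\le k$. If $\tau$ is the resulting transcript, then
\[
\Pr\big[(\tau,u,v)\text{ is not safe}\big]\le2^{1-k}+24Nk^2\gamma^{-4}\,2^{q-k}.
\]
\end{lemma}
\begin{proof}
Given $u$, a particular transcript $\tau$ has probability at most $\dens(\A_{\tau,u})$. So Alice's set fails to be large with probability at most $2^q2^{-2k}\le2^{-k}$. The same holds for Bob.

Let $\alpha$ be uniform on a large set $\A_{\tau,u}$. Every exposed vertex has $\Delta(\alpha(a))\ge\gamma^2$ by Fact~\ref{fact:pinsker}. By Fact~\ref{fact:shearer}, at most $\ell=\lfloor2k/\gamma^2\rfloor$ vertices are exposed.

Now fix $\tau$. The exposed left vertices depend only on $u$, and the exposed right vertices only on $v$. Hence there are selections $a_1,\dots,a_\ell$ such that, for every $u$, each exposed vertex over $u$ is among $a_1(u),\dots,a_\ell(u)$. Choose $b_1,\dots,b_\ell$ likewise for the right side. By Lemma~\ref{lem:hash}, the fraction of pairs $(u,v)$ for which some edge of $\E(u,v)$ has both ends exposed is at most $\ell^2\cdot6N2^{-k}$. A union bound over the $2^q$ transcripts completes the proof.
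\end{proof}

\begin{theorem}\label{thm:task2}
Let $F_2$ be Task 2 with $N=k$. Then $\R(F_2)\ge k-O(\log k)$. For every $n$, the problem $F_2^n$ has a deterministic protocol of cost at most $k+3n$.
\end{theorem}
\begin{proof}
Divide the instances into blocks of $k$, padding the last block with zero strings. For each block, Charlie announces $\sigma=h(U,V)$. For the $i$-th instance of the block, Alice announces her bit at $(i,U,\sigma)$ and Bob his bit at $(i,V,\sigma)$. Charlie outputs this edge and the two bits. The cost is $k\lceil n/k\rceil+2n\le k+3n$.

For the lower bound, use uniform inputs and a deterministic protocol of cost $q\le k$. Take $M=2$ and $\gamma=1/10$. Charlie's output is determined by $(\tau,u,v)$. Given this triple, $(\alpha,\beta)$ is uniform on $\A_{\tau,u}\times\B_{\tau,v}$. If the triple is safe, every edge of $\E(u,v)$ has an end that is not exposed. Charlie's bit for that end is correct with probability at most $0.6$. By Lemma~\ref{lem:safe}, he succeeds with probability at most $0.6+2^{1-k}+O(k^32^{q-k})$. This is below $2/3$ unless $q\ge k-3\log k-O(1)$.
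\end{proof}

\section{A total Boolean function for four parties}\label{sec:main}

\subsection{Definition and main theorem}

Take $N=k$. Let $M=2^c$ be the least power of two that is at least $2400k$, and let the set of labels be $\Gamma=\FF_2^c$.

A \emph{table} has an entry in $\Gamma$ at each position $(e,j,j')\in\E\times\Gamma\times\Gamma$. Tables form a vector space $\W_\circ$ over $\FF_2$. Put
\[
\W_\ast=\W_\circ\otimes\FF_2^{\LL\times\Gamma}\otimes\FF_2^{\RR\times\Gamma},\qquad
\W=\W_\circ\oplus\W_\ast^{\,\Gamma}.
\]
An element $z\in\W$ thus consists of a table $z^\circ$ and of $M$ \emph{cells} $z^w\in\W_\ast$, indexed by $w\in\Gamma$. For $\alpha\in\Gamma^\LL$, let $\hat\alpha\in\FF_2^{\LL\times\Gamma}$ have a $1$ at $(a,j)$ exactly when $\alpha(a)=j$. Define $\hat\beta$ similarly.

\begin{definition}[Task 3]\label{def:f}
Alice holds $(u,\alpha)\in\Sigma\times\Gamma^\LL$ and Bob holds $(v,\beta)\in\Sigma\times\Gamma^\RR$. Charlie holds $(u',v',s)$ and Dave holds $(u'',v'',t)$, both in $\Sigma\times\Sigma\times\W$. Put $z=s+t$. The function $f$ equals $1$ if $u=u'=u''$, $v=v'=v''$, and there is a $w\in\Gamma$ such that
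\begin{align}
z^\circ[e,\alpha(a),\beta(b)]&=w\quad\text{for every edge }e=(a,b)\in\E(u,v),\label{eq:F1}\\
z^w&=z^\circ\otimes\hat\alpha\otimes\hat\beta.\label{eq:F2}
\end{align}
On all other inputs $f$ equals $0$.
\end{definition}

When \eqref{eq:F2} holds, condition \eqref{eq:F1} is equivalent to
\begin{equation}\label{eq:F3}
\sum_{j,j'\in\Gamma}z^w\big[(e,j,j'),(a,j),(b,j')\big]=w\quad\text{for every edge }e=(a,b)\in\E(u,v).
\end{equation}
This is a system of affine equations in $z^w$ alone.

We use two input distributions. In both, $u,v,\alpha,\beta$ are independent and uniform, and Charlie and Dave hold correct copies of $(u,v)$.
\begin{itemize}
\item Under $\nu$, the shares $s,t$ are uniform and independent of everything else.
\item Under $\mu$, we draw an independent uniform $w\in\Gamma$. The pair $(s,t)$ is then uniform subject to \eqref{eq:F1} and \eqref{eq:F2}.
\end{itemize}

\begin{theorem}\label{thm:main}
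The function $f$ has the following properties.
\begin{enumerate}
\item For every $n$, the problem $f^n$ has a protocol of cost $k+O(n\log(kn))$ that errs with probability at most $1/100$ on every input. Moreover $\AC(f)=O(\log k)$.
\item Every protocol that computes $f$ with error at most $1/3$ under $\frac12(\mu+\nu)$ has cost at least $k-O(\log k)$.
\end{enumerate}
In particular, $\R(f)=k\pm O(\log k)$.
\end{theorem}

\begin{proof}
We prove the two parts in turn.

\medskip
\noindent\textbf{Achievability.} Divide the instances into blocks of at most $k$, and run the following protocol on each block.

\begin{mdframed}
\textbf{Input:} At most $k$ instances of $f$, and an integer parameter $r$.

\smallskip
\noindent\textbf{Shared resources:} Public coins.

\smallskip
\noindent\textbf{The protocol:}
\begin{enumerate}
\item For each instance, the parties test $u=u'=u''$ and $v=v'=v''$ by announcing $r$ random parities of each string. An instance that fails gets the answer $0$ and takes no further part.
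\item Each party arranges its strings into tuples $U,V\in\Sigma^k$. Failed instances and unused coordinates are filled with zero strings. Charlie announces $\sigma=h(U,V)$.
\item For each remaining instance $i$, let $a=(i,U,\sigma)$, $b=(i,V,\sigma)$ and $e=(a,b)$. Using the inputs of this instance, Alice announces $\alpha(a)$ and Bob announces $\beta(b)$. Charlie and Dave announce the entries of $s^\circ$ and $t^\circ$ at $(e,\alpha(a),\beta(b))$. Let $w$ be their sum.
\item For each remaining instance, the parties test \eqref{eq:F2} by checking, for $8r$ independent uniform triples $(r_0,r_1,r_2)$, that
\[
\langle r_0\otimes r_1\otimes r_2,\,s^w+t^w\rangle=\langle r_0,s^\circ+t^\circ\rangle\,\langle r_1,\hat\alpha\rangle\,\langle r_2,\hat\beta\rangle.
\]
Charlie and Dave also check $r$ random $\FF_2$-linear combinations of the equations \eqref{eq:F3}. The answer is $1$ if every check passes, and $0$ otherwise.
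\end{enumerate}
\end{mdframed}

Each check in Step 4 costs $O(1)$ bits, because every party computes the parities of its own data locally. The total cost for $n$ instances is therefore $k\lceil n/k\rceil+O(n(c+r))$.

Step 1 overlooks a mismatch in a given instance with probability at most $2^{-r}$. Suppose that it overlooks none in the block. Then the parties agree on $U$ and $V$, and in Step 3 the edge $e$ lies over the pair $(u,v)$ of instance $i$.

If $f=1$ on this instance, the announced $w$ is the one in Definition~\ref{def:f}, and all checks pass. If $f=0$, then \eqref{eq:F2} or \eqref{eq:F3} fails for the announced $w$. By Fact~\ref{fact:tests}, this escapes detection with probability at most $\max\{(7/8)^{8r},2^{-r}\}=2^{-r}$.

So all answers are correct except with probability $2n2^{-r}$, and each single answer is correct except with probability $(k+1)2^{-r}$. Taking $r=\lceil\log(200n)\rceil$ gives the bound for $f^n$. Taking $r=\lceil\log(3k+3)\rceil$ gives $\AC(f)=O(\log k)$.

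\medskip
\noindent\textbf{Converse.} Fix a deterministic protocol of cost $q\le k$, and define safe triples with $\gamma=1/M$. Let $\SSS_{\tau,u,v}$ be the set of $s$ such that $(u,v,s)$ is in Charlie's side of $\tau$. Define $\T_{\tau,u,v}$ likewise for Dave. Call $(\tau,u,v)$ \emph{good} if it is safe and both of these sets have density at least $2^{-2k}$.

Under $\nu$ and given $(u,v)$, a transcript $\tau$ has probability at most $\dens(\SSS_{\tau,u,v})$, and at most $\dens(\T_{\tau,u,v})$. Hence each of the two density conditions fails with probability at most $2^{-k}$. Together with Lemma~\ref{lem:safe}, this gives
\[
\Pr_\nu\big[(\tau,u,v)\text{ is not good}\big]\le2^{2-k}+24k^3M^4\,2^{q-k}.
\]
Since $M=O(k)$, the right side is at most $1/10$ whenever $q\le k-7\log k-c_0$, for an absolute constant $c_0$. Assume that $q$ is this small.

By Lemma~\ref{lem:key} below, every good triple satisfies $\Pr_\mu[\tau\mid u,v]\ge0.9\Pr_\nu[\tau\mid u,v]$. The pair $(u,v)$ is uniform under both distributions. Summing over the good triples whose transcript rejects, we get
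\[
\Pr_\mu[\text{reject}]\ge0.9\,\big(\Pr_\nu[\text{reject}]-0.1\big)\ge\Pr_\nu[\text{reject}]-0.2.
\]
Under $\mu$ we always have $f=1$. Under $\nu$ each cell is uniform and independent of $(z^\circ,\alpha,\beta)$, so $\Pr_\nu[f=1]\le M/|\W_\ast|\le0.01$. The error under $\frac12(\mu+\nu)$ is therefore at least
\[
\tfrac12\Big(\Pr_\mu[\text{reject}]+\Pr_\nu[\text{accept}]-0.01\Big)\ge\tfrac12(0.8-0.01)>\tfrac13.
\]
The same bound holds for randomized protocols, by averaging over the coins.
\end{proof}

\begin{lemma}\label{lem:key}
If $(\tau,u,v)$ is good, then $\Pr_\mu[\tau\mid u,v]\ge0.9\,\Pr_\nu[\tau\mid u,v]$.
\end{lemma}

\noindent{\it Proof outline:} Given $\alpha,\beta,w$, the distribution $\mu$ couples $s$ and $t$ only through one linear map $L$. If $Ls$ and $Lt$ are nearly uniform on the sides of Charlie and Dave, this coupling cannot make the transcript much less likely. They are nearly uniform on average, because the transcript has located neither the selected entries nor the selected cell.

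\begin{proof}
Abbreviate the four sets determined by $(\tau,u,v)$ as $\A,\B,\SSS,\T$. By Fact~\ref{fact:box},
\begin{align}
\Pr_\nu[\tau\mid u,v]&=\dens(\A)\,\dens(\B)\,\dens(\SSS)\,\dens(\T),\label{eq:nu}\\
\Pr_\mu[\tau\mid u,v]&=\dens(\A)\,\dens(\B)\;\Ex_{\alpha,\beta,w}\Pr_\mu\big[s\in\SSS,\ t\in\T\mid u,v,\alpha,\beta,w\big].\label{eq:mu}
\end{align}
Here and below, $\Ex_{\alpha,\beta,w}$ is the uniform average over $\A\times\B\times\Gamma$.

Fix $\alpha,\beta,w$, and let
\[
P=\big\{(e,\alpha(a),\beta(b)):\ e=(a,b)\in\E(u,v)\big\}
\]
be the set of selected positions. Define the linear map
\[
L:\W\to\Gamma^P\oplus\W_\ast,\qquad Ls=\big(s^\circ_P,\ s^w+s^\circ\otimes\hat\alpha\otimes\hat\beta\big).
\]
It is surjective, since $s^\circ_P$ and $s^w$ can be chosen freely. Conditions \eqref{eq:F1} and \eqref{eq:F2} say exactly that $Ls+Lt=y$, where $y=((w,\dots,w),0)$. So under $\mu$ we may draw $x$ uniformly from the range of $L$, and then draw $s$ and $t$ independently and uniformly from $L^{-1}(x)$ and $L^{-1}(x+y)$.

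Let $S$ be uniform on $\SSS$ and $T$ uniform on $\T$. Let $\varphi$ and $\psi$ be the densities of the laws of $LS$ and $LT$ with respect to the uniform distribution on the range of $L$. The fraction of $L^{-1}(x)$ that lies in $\SSS$ is $\dens(\SSS)\varphi(x)$, and similarly for $\T$. Hence
\begin{equation}\label{eq:couple}
\Pr_\mu\big[s\in\SSS,\ t\in\T\mid u,v,\alpha,\beta,w\big]=\dens(\SSS)\,\dens(\T)\;\Ex_x\big[\varphi(x)\psi(x+y)\big].
\end{equation}
For non-negative numbers $g,g'$ we have
\[
gg'\ge\min\{g,1\}\min\{g',1\}\ge1-(1-g)_+-(1-g')_+.
\]
Also, $\Ex_x(1-\varphi(x))_+$ is the total variation distance of $LS$ from uniform, and likewise for $\psi$ and $LT$. Fact~\ref{fact:pinsker} now gives
\[
\Ex_x\big[\varphi(x)\psi(x+y)\big]\ge1-\sqrt{\Delta(LS)}-\sqrt{\Delta(LT)}.
\]
By Claim~\ref{claim:def} and concavity of the square root, the average of the right side over $\alpha,\beta,w$ is at least $1-2\sqrt{6k/M}\ge0.9$. Combining this with \eqref{eq:nu}, \eqref{eq:mu} and \eqref{eq:couple} proves the lemma.
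\end{proof}

It remains to prove the estimate used in the last step.

\begin{claim}\label{claim:def}
$\Ex_{\alpha,\beta,w}\,\Delta(LS)\le6k/M$, and the same holds for $T$.
\end{claim}
\begin{proof}
For fixed $\alpha,\beta,w$, the chain rule and conditioning on all of $S^\circ$ give
\[
\mathrm H(LS)\ge\mathrm H(S^\circ_P)+\mathrm H\big(S^w+S^\circ\otimes\hat\alpha\otimes\hat\beta\mid S^\circ\big)=\mathrm H(S^\circ_P)+\mathrm H(S^w\mid S^\circ).
\]
Thus $\Delta(LS)\le\Delta(S^\circ_P)+\Delta(S^w\mid S^\circ)$. We know that $\Delta(S)\le2k$, and the law of $S$ does not depend on $\alpha,\beta,w$.

Since $w$ is uniform over the $M$ cells, Fact~\ref{fact:shearer} gives $\Ex_w\,\Delta(S^w\mid S^\circ)\le2k/M$.

Next consider a position $(e,j,j')$ with $e=(a,b)$. If $e\notin\E(u,v)$, the position is never in $P$. Otherwise it is in $P$ only when $\alpha(a)=j$ and $\beta(b)=j'$. The triple is safe, so one of $a,b$ is not exposed, and this event has probability at most $1/M+\gamma=2/M$. Fact~\ref{fact:shearer} gives $\Ex_{\alpha,\beta}\,\Delta(S^\circ_P)\le4k/M$. Adding the two bounds proves the claim.
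\end{proof}

\subsection{Comparison with earlier separations}

Ganor, Kol and Raz~\cite{GKR} proved an exponential gap between amortized and one-shot complexity for two parties, under a fixed input distribution; a simpler proof is in~\cite{RS}. In those examples the low-information protocol is far longer than the optimal one, and the total cost still grows with $n$ as the distributional form of~\eqref{eq:bbcr} requires. Theorem~\ref{thm:main} concerns the worst-case complexity of a total function, and it violates~\eqref{eq:bbcr} itself.

The gaps between information and communication on a blackboard found in~\cite{BO,KOS} are at most of the order of the number of parties, and so are bounded when that number is fixed. Mackenzie and Saffidine~\cite{MS} refuted the strongest form of the direct sum conjecture for total functions in the two-party deterministic model, with a constant-factor saving. We know of no earlier problem for a fixed number of parties in which many instances have essentially the same total randomized cost as one, with that cost unbounded.

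\section{Consequences for multi-party information complexity}\label{sec:cons}

The following definition isolates the first step of the two-party argument.

\begin{definition}
A \emph{cost measure} for $p$ parties assigns a number $\IC_\lambda(\pi)$ to each protocol $\pi$ and input distribution $\lambda$. It has the \emph{embedding property} if there is a constant $\kappa$ for which the following holds. Whenever $F^n$ has a protocol of cost $C$ and error $\epsilon$, and $\lambda$ is a distribution on the inputs of $F$, the problem $F$ has a protocol $\pi$ of cost at most $C$ and error at most $\epsilon$ with $\IC_\lambda(\pi)\le\kappa C/n$.
\end{definition}

For two parties, internal information cost has this property~\cite{BBCR}. It also supports simulation, with constant error, using $\tilde O(\sqrt{IC})$ bits~\cite{BBCR} or $2^{O(I+1)}$ bits~\cite{Bra}, where $I=\IC_\lambda(\pi)$. For more parties the embedding property rules out compression, however the measure is defined.

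\begin{cor}\label{cor:noIC}
Let $\IC$ be any cost measure with the embedding property.
\begin{enumerate}
\item For three parties, there are a distribution $\lambda$ and a protocol $\pi$ of cost at most $k$ with $\IC_\lambda(\pi)=2^{-\Omega(k)}$, such that reproducing the outputs of $\pi$ needs $k/2-4$ bits.
\item For four parties, there are a distribution $\lambda$ and a protocol $\pi$ of cost $O(k)$ for a total Boolean function with $\IC_\lambda(\pi)=O(\log k)$, such that reproducing the output of $\pi$ needs $k-O(\log k)$ bits.
\end{enumerate}
Here reproducing means matching the joint distribution of inputs and outputs under $\lambda$ to within total variation distance $1/4$.
\end{cor}
\begin{proof}
For the first part, apply the embedding property to the protocol for $F_1^N$ in Theorem~\ref{thm:task1}, with $\lambda$ uniform. For the second, apply it to the protocol of Theorem~\ref{thm:main} with $n=\lfloor k/\log k\rfloor$ and $\lambda=\frac12(\mu+\nu)$. In both cases, a protocol reproducing the outputs of $\pi$ has error at most $1/4+1/100<1/3$ under $\lambda$. The lower bounds of the two theorems therefore apply.
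\end{proof}

\subsection*{Conclusion}

With correlated inputs, one message can serve many independent instances at once. This destroys the direct sum property for search problems with three parties and for total Boolean functions with four. An information measure for these models can be bounded by the amortized cost, or it can support compression, but it cannot do both.

Several questions remain. Our function is not explicit, because $h$ is chosen at random, and its inputs have length $2^{O(k^2)}$. We do not know whether three parties suffice for a Boolean function, or whether a Boolean example exists in the number-on-the-forehead model. Finally, all our protocols use a message from Charlie to the senders. We do not settle the direct sum question for correlated inputs in the model without feedback, which is the setting of the compression theorem of~\cite{AY}.

\end{document}
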